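\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\GL}{\pmb{GL}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\hO}{\widehat{\mathcal O}}

\begin{document}
\title{Isomorphisms and specializations of truncated Barsotti--Tate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
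\maketitle

\noindent
{\bf Abstract.} Let $k$ be an algebraically closed field of characteristic $p>0$. We show that, up to perfection and smooth factors, every singularity of an equidimensional $k$-scheme of finite type occurs in the closure of a central leaf of a Siegel moduli scheme. The same holds for level $m$ strata for each $m\ge 2$, and in the unpolarized context. The proof embeds the degeneration order of configurations of subspaces into the specialization relation of $p$-divisible groups. We also reduce the isomorphism problem for truncated Barsotti--Tate groups of any level to a linear one, and we obtain a complete system of numerical invariants that go up under specializations. For groups defined over finite fields, geometric isomorphism is decidable in polynomial time, while specialization is NP-hard from level $2$ on.

\section{Introduction}

We fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. We abbreviate {\it truncated Barsotti--Tate group of level $m$} as $BT_m$. Let $k_1$ be an algebraic closure of $k((\tau))$. Let $B'$ and $B$ be two $BT_m$'s (or two $p$-divisible groups) over $k$. We say that $B'$ {\it specializes} to $B$ if $B$ has a lift to $k[[\tau]]$ whose pull-back to $k_1$ is isomorphic to $B'_{k_1}$. The {\it $i$-number} $n_D$ of a $p$-divisible group $D$ over $k$ is the least $n$ such that $D[p^n]$, the dimension, and the codimension determine $D$. It does not change under extensions of $k$, cf. [GV, Cor. 4 (c)].

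Gabber and Vasiu ask how to classify $BT_m$'s, how to decide which of them specialize to which, and which invariants go up under specializations (see [GV, Sect. 1, Problems 2 to 4]). For $m=1$ there are finitely many isomorphism classes of each height, and their specializations are described by Weyl groups (see [Kr], [We], and [PWZ]). The optimal upper bounds of $n_D$ are obtained in [LNV]. For $p$-divisible groups, the specialization problem is the problem of describing the boundaries of Oort's {\it central leaves} (see [Oo2, 6.10] and [Hi, Problem 1.1]). The papers [HH] and [Hi] study it for minimal $p$-divisible groups, for which it is a level $1$ problem. Singularities of closures of level $1$ strata are studied in [KL].

We treat arbitrary levels. We find that from level $2$ on, specializations are as complicated as algebraic varieties are, whereas isomorphisms remain a matter of linear algebra.

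\subsection{Specializations}\label{S11}

Let $R_D$ be the universal deformation ring of $D$ in characteristic $p$. For a second $p$-divisible group $D'$ over $k$, let $\mathcal C(D',D)$ be the set of points of $\Spec R_D$ at which the universal deformation is geometrically isomorphic to $D'$. It is locally closed, cf. [Oo2, Thm. 2.2]. Let $Z(D',D)$ be its reduced closure. Thus $D'$ specializes to $D$ if and only if $Z(D',D)\ne\emptyset$. If $m\ge\max\{1,n_{D'}\}$, then $\mathcal C(D',D)$ is also the {\it level $m$ stratum} defined by $D'[p^m]$. In this case $D'$ specializes to $D$ if and only if $D'[p^m]$ specializes to $D[p^m]$, as each lift of $D[p^m]$ to $k[[\tau]]$ comes from a lift of $D$ (cf. [Il, Thm. 4.4]).

Let $\mathcal A_g$ be the moduli scheme over $k$ of principally polarized abelian varieties of dimension $g$, with a level structure of some level at least $3$ and prime to $p$. Its central leaves (resp. level $m$ strata) are the loci on which the geometric isomorphism class of the principally quasi-polarized $p$-divisible group (resp. $BT_m$) is constant.

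\begin{thm}\label{T1}{\bf (Universality Principle)}
Let $\cX$ be an equidimensional $k$-scheme of finite type and let $x\in\cX(k)$. The following two properties hold:

\medskip
{\bf (a)} There exist $p$-divisible groups $D'$ and $D$ over $k$ with $n_{D'}\le 2$, and an integer $a\ge0$, such that $Z(D',D)$ and $\Spec\hO_{\cX,x}[[t_1,\ldots,t_a]]$ have $k$-isomorphic perfections.

\smallskip
{\bf (b)} There exist a central leaf $C$ of some $\mathcal A_g$, a $k$-valued point $z$ of its closure $\bar C$, and an integer $a\ge0$, such that $\hO_{\bar C,z}$ and $\hO_{\cX,x}[[t_1,\ldots,t_a]]$ have $k$-isomorphic perfections. Moreover, $C$ is a level $m$ stratum for all $m\ge2$.
\end{thm}

Central leaves are smooth and equidimensional, cf. [Oo2, Thm. 3.13]. Thus Theorem \ref{T1} (b) gives the full list of the singularities of their closures, up to perfection and smooth factors. For instance, these closures can have any number of branches, and they need not be locally connected in codimension one. The height of $D$ and the integer $g$ depend on $\cX$. We do not know whether the theorem holds for reduced $\cX$ without passing to perfections.

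\begin{cor}\label{C1}
If $k=\bar{\mathbb F}_p$ and $p>2$, then Theorem \ref{T1} (b) holds with $\bar C$ the Zariski closure of the prime-to-$p$ Hecke orbit of a point of $\mathcal A_g(k)$.
\end{cor}

Theorem \ref{T1} rests on an exact solution of the specialization problem for a large class of groups. Let $l\ge1$ and let $n_0,\ldots,n_l$ be positive integers. Let $\Rep$ be the variety of tuples $\pi=(\pi_j)_{1\le j\le l}$ of surjective linear maps $\pi_j:k^{n_0}\to k^{n_j}$. The group $L:=\prod_{j=0}^l\GL_{n_j}$ acts on $\Rep$. Its orbits are the isomorphism classes of configurations of $l$ subspaces of $k^{n_0}$ of codimensions $n_1,\ldots,n_l$. In Subsection \ref{S41} we attach to each $\pi\in\Rep(k)$ two explicit $p$-divisible groups $D_\pi$ and $D'_\pi$ of height $\sum_{j=0}^l(6j+7)n_j$.

\begin{thm}\label{T2}{\bf (Embedding Principle)}
Let $\pi,\pi'\in\Rep(k)$. The $i$-number of $D'_{\pi'}$ is at most $2$, and $D'_{\pi'}$ specializes to $D_\pi$ if and only if $\pi$ belongs to the closure of the orbit $L\pi'$.
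\end{thm}

\subsection{Isomorphism classes}

Let $W(k)$ be the ring of Witt vectors of $k$, let $\sigma$ be its Frobenius automorphism, and let $W_m(k):=W(k)/(p^m)$. Let $B$ be a $BT_m$ over $k$ with contravariant Dieudonn\'e module $(M,\phi,\vartheta)$. The linearizations of $\phi$ (leftwards) and $\vartheta$ (rightwards) form a diagram of $W_m(k)$-{\it linear} maps
$$\Delta_N(B):\qquad M\rightleftarrows M^{(\sigma)}\rightleftarrows\cdots\rightleftarrows M^{(\sigma^N)}.$$
A morphism of such diagrams is a tuple of $N+1$ linear maps that commute with the arrows. These maps are not required to be Frobenius twists of each other.

For a finite commutative group scheme $G$ over $k$, let $\gamma_{B,G}$ be the dimension of the group scheme $\pmb{Hom}(B,G)$. If $B'$ specializes to $B$, then $\gamma_{B',G}\le\gamma_{B,G}$, by the semicontinuity of fibre dimensions along the zero section.

\begin{thm}\label{T3}{\bf (Linearization Principle)}
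Let $B$ and $B'$ be $BT_m$'s over $k$ of the same dimension and the same height $r$. Let $N:=2mr^2+1$. The following three statements are equivalent:

\medskip
{\bf (i)} $B$ and $B'$ are isomorphic;

\smallskip
{\bf (ii)} $\Delta_N(B)$ and $\Delta_N(B')$ are isomorphic;

\smallskip
{\bf (iii)} we have $\gamma_{B,G}=\gamma_{B',G}$ for all finite commutative group schemes $G$ over $k$.
\end{thm}

In the next corollary, a $BT_m$ over $\mathbb F_q$ is given by the matrices of $\phi$ and $\vartheta$ over $W_m(\mathbb F_q)$.

\begin{cor}\label{C2}
{\bf (a)} One can decide in deterministic polynomial time whether two $BT_m$'s over $\mathbb F_q$ are isomorphic over $\bar{\mathbb F}_q$.

\smallskip
{\bf (b)} For each fixed $p$ and $m\ge2$, it is NP-hard to decide for two $BT_m$'s over $\mathbb F_p$ whether the first one specializes to the second one over $\bar{\mathbb F}_p$.
\end{cor}

\subsection{On the proofs}

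Section \ref{S2} proves Theorem \ref{T3} and is independent of the other sections. It combines a form of Lang's theorem, close in spirit to the level $1$ arguments of [PWZ], with a theorem of Auslander.

Section \ref{S3} constructs a smooth family of $p$-divisible groups which, over perfect rings, split into $l+1$ factors with slopes in disjoint intervals. Each factor carries a versal Hasse--Witt matrix. In Section \ref{S4} we glue the factors along the maps $\pi_j$, by isogenies of the kind used by Moret-Bailly in [MB]. The slopes allow us to undo the gluing in every degeneration. This identifies the whole closure of a leaf, with all its branches, with the closure of an orbit of $L$ (see Theorem \ref{T4}). Section \ref{S5} produces arbitrary singularities in these orbit closures. There we use Tougeron's form of Hensel's lemma and the idea, due to von Staudt and Mn\"ev, of encoding equations by incidences (see [Mn]; see [Vk] for universality theorems for other moduli spaces). Appendix A contains two lemmas on arcs.

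\section{Linear diagrams}\label{S2}

Statement (i) of Theorem \ref{T3} clearly implies (ii) and (iii). We prove the two converses.

\subsection{Proof that (ii) implies (i)}\label{S21}

Let $(M',\phi',\vartheta')$ be the Dieudonn\'e module of $B'$ and let $\ell:=mr^2$. We use only that $M$ and $M'$ have rank at most $r$. For linear maps $f,f^+:M\to M'$, we write $f\to f^+$ if $f\phi=\phi'f^+$ and $f^+\vartheta=\vartheta'f$. Statement (ii) says that there exists a chain $f_0\to f_1\to\cdots\to f_{2\ell+1}$ of linear isomorphisms. We have to find a linear isomorphism $f$ with $f\to f$. The relation $\to$ is compatible with sums, composites, and inverses, and $f\to f^+$ implies $\sigma(w)f\to wf^+$ for $w\in W(k)$.

We use the same relation on the algebra $\End(M)$ of linear endomorphisms of $M$. Let $\Lambda_i^+$ (resp. $\Lambda^-_i$) be the set of elements that begin (resp. end) a chain with $i$ arrows. These sets form two decreasing sequences of $W(k)$-subalgebras, in which each term determines the next one by a fixed rule. As $\End(M)$ has length at most $\ell$, both sequences are constant for $i\ge\ell$. Let
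$$\Lambda:=\Lambda_\ell^+\cap\Lambda_\ell^-\quad\text{and}\quad \Sigma:=\{(a,b)\in\Lambda^2\mid a\to b\}.$$
Due to this constancy, both projections $\Sigma\to\Lambda$ are surjective. We view $\Sigma$ as a $W(k)$-algebra via $w(a,b)=(\sigma(w)a,wb)$. The chain $(f_i^{-1}f_{i+1})_{0\le i\le2\ell}$ shows that $u_0:=f_\ell^{-1}f_{\ell+1}$ belongs to $\Lambda^\times$.

We view $W(k)$-modules of finite length as perfect affine spaces over $k$. The group $\Sigma^\times$ acts on the irreducible variety $\Lambda^\times$ by $u\mapsto aub^{-1}$. The stabilizer of $u$ is an open subset of the kernel of the additive map
$$\Sigma\to\Lambda,\qquad (a,b)\mapsto au-ub.$$
Modulo $p$, this map is the sum of a $\sigma$-linear map and a surjective linear map. It is thus a smooth homomorphism of vector groups, and so it is surjective. As $p^m\Lambda=0$, the map itself is surjective. Therefore all stabilizers have dimension $\dim(\Sigma)-\dim(\Lambda)$. Hence all orbits are open, and there is only one orbit.

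We write $u_0=ab^{-1}$ with $(a,b)\in\Sigma^\times$. Then $f:=f_\ell a=f_{\ell+1}b$ satisfies $f\to f$.\eop

\subsection{Proof that (iii) implies (i)}\label{S22}

We consider diagrams $Q=(Q_0\rightleftarrows\cdots\rightleftarrows Q_N)$ of finitely generated $W_m(k)$-modules in which opposite arrows have composite $p$. They are the finitely generated modules over a $W_m(k)$-algebra $\Pi_N$, which is free of rank $(N+1)^2$. By a theorem of Auslander (see [Bo]), such a module $Q'$ is determined up to isomorphism by the $W(k)$-lengths of the modules $\Hom(Q,Q')$.

Let $B_0$ and $B_0'$ be the local-local parts of $B$ and $B'$. Let $e$ be such that $\phi^e$ and $\vartheta^e$ annihilate their Dieudonn\'e modules. Given $Q$, let $M_Q$ be the Dieudonn\'e module generated by $\oplus_iQ_i^{(\sigma^{-i})}$ subject to the following relations: it is annihilated by $\phi^e$ and $\vartheta^e$, and $\phi$ and $\vartheta$ agree with the arrows of $Q$ wherever these are defined. It has finite length, so it is the Dieudonn\'e module of a local-local group scheme $G$. For perfect fields $K\supset k$ we have functorial identifications
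$$\Hom(B_K,G_K)=\Hom(B_{0,K},G_K)=W(K)\otimes_{W(k)}\Hom(Q,\Delta_N(B_0)).$$
Thus $\gamma_{B,G}$ is the length of $\Hom(Q,\Delta_N(B_0))$, and similarly for $B'$. So (iii) implies that $\Delta_N(B_0)\cong\Delta_N(B_0')$. From Subsection \ref{S21} we get $B_0\cong B_0'$. As $B$ and $B'$ have the same dimension and height, their multiplicative parts are isomorphic, and so are their \'etale parts. This ends the proof of Theorem \ref{T3}.\eop

\subsection{Proof of Corollary \ref{C2} (a)}

The two diagrams are modules over the analogue of $\Pi_N$ over $W_m(\mathbb F_q)$. This finite ring and the two modules can be written down in polynomial time. If the modules become isomorphic over $W_m(\mathbb F_{q^e})$, then their $e$-th powers are isomorphic, and so they are isomorphic by the Krull--Schmidt theorem. Isomorphism of finite modules over a finite ring is decidable in deterministic polynomial time, cf. [CT, Cor. 1.2]. We conclude by Theorem \ref{T3}.\eop

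\section{Deformations of constant Jordan type}\label{S3}

Let $n_0,\ldots,n_l$ be as in Subsection \ref{S11}. For $0\le j\le l$ let
$$h_j:=3(j+1)\quad\text{and}\quad q_j:=p^{h_j}=q_0^{j+1}.$$
Let $M(h)$ be the Dieudonn\'e module with basis $e,\phi e,\ldots,\phi^{h-1}e$ and with $\phi^he=pe$. Its slope is $1/h$. Let $M(h,h+1)$ be the one with basis $e,\ldots,\phi^{h-1}e,e',\ldots,\phi^he'$ and with
$$\phi^he=pe'\quad\text{and}\quad\phi^{h+1}e'=pe.$$
Its slope is $2/(2h+1)$. Let $E$ and $E'$ be the $p$-divisible groups over $k$ with Dieudonn\'e modules
$$M:=\bigoplus_{j=0}^lM(h_j,h_j+1)^{n_j}\quad\text{and}\quad M':=\bigoplus_{j=0}^l\bigl(M(h_j)\oplus M(h_j+1)\bigr)^{n_j}.$$

In Sections \ref{S3} and \ref{S4} we treat two cases at once. In the {\it unpolarized case}, $\tilde D$ stands for $D$. In the {\it polarized case}, $\tilde D$ stands for the product $D\times D^{\rm t}$ of $D$ with its dual, endowed with the standard principal quasi-polarization. In this case deformations, isomorphisms, $R_{\tilde D}$, $\mathcal C(\tilde D',\tilde D)$, and $Z(\tilde D',\tilde D)$ refer to principally quasi-polarized groups (the set $\mathcal C(\tilde D',\tilde D)$ is locally closed by [Oo2, Thm. 3.3]). There exists a point $z\in\mathcal A_g(k)$ with the same Newton polygon as $\tilde D$, cf. [Oo1]. After moving $z$ by a quasi-isogeny, we can assume that its principally quasi-polarized $p$-divisible group is $\tilde D$. Then $R_{\tilde D}=\hO_{\mathcal A_g,z}$ by the Serre--Tate theorem.

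On both $M/pM$ and $M'/pM'$, the operator $\phi$ is nilpotent, with $n_j$ Jordan blocks of each of the sizes $h_j$ and $h_j+1$. On the reductions modulo $p$ of their duals we have $\phi^2=0$. Thus in both cases, $\phi$ modulo $p$ has the same Jordan type for $\tilde E$ and for $\tilde E'$.

\subsection{The stratum $\cS$}\label{S31}

Let $\mathcal E$ be a deformation of $\tilde E$ over a local $k$-algebra $S$. Let $H$ be the evaluation at $S$ of its Dieudonn\'e crystal and let $\omega\subset H$ be the Hodge filtration. We have linear maps $F:H^{(p)}\to H$ and $V:H\to H^{(p)}$ with $\Ker(F)=\Image(V)=\omega^{(p)}$ and $\Ker(V)=\Image(F)$. For $i\ge1$ let
$$N_i:=\Image(F^i:H^{(p^i)}\to H)\quad\text{and}\quad I_i:=\omega\cap N_i.$$
The module $N_1$ is a direct summand, and it is Lagrangian in the polarized case. The map $F$ induces isomorphisms
$$\bigl(H/(N_i+\omega)\bigr)^{(p)}\cong N_1/N_{i+1}.\leqno(1)$$

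Let $\cS$ be the largest closed subscheme of $\Spec R_{\tilde E}$ over which all the modules $H/(N_i+\omega)$ are free. Over $\cS$, all $N_i$ and $I_i$ are direct summands whose formation commutes with base change, cf. (1).

We work over $\cS$. Let $h:=h_j$. The module
$$U_j:=I_{h-1}/I_h\subset N_{h-1}/N_h$$
is free of rank $n_j$, the number of Jordan blocks of size $h$. The rule $F^{h-1}(w)\mapsto V(w)$ defines an isomorphism
$$N_{h-1}/N_h\cong\omega^{(q_j)}/V(\Ker(F^{h-1})).$$
The natural map from $I_{h-1}^{(q_j)}$ to the right hand side is an isomorphism. It suffices to check this at the closed point. There $I_{h-1}$ is the Hodge filtration of the summands of $M$ of index at least $j$, while $V(\Ker(F^{h-1}))$ is the twist of the Hodge filtration of all the other summands. We thus get a surjection
$$\theta_j:N_{h-1}/N_h\cong I_{h-1}^{(q_j)}\twoheadrightarrow U_j^{(q_j)}.$$
Let $A_j:U_j\to U_j^{(q_j)}$ be the restriction of $\theta_j$.

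At the closed point, $U_j$ has a {\it standard basis}, formed by the classes of the elements $\phi^{h-1}e$ of the $n_j$ copies of $M(h,h+1)$. There we have $A_j=0$, as $\vartheta e=\phi^he'$. We lift the standard basis to $\cS$ and we view $A_j$ as a matrix.

\begin{lemma}\label{L1}
The ring $\mathcal O(\cS)$ is a ring of formal power series over $k$. The entries of $A_0,\ldots,A_l$ are part of a regular system of parameters of it.
\end{lemma}

\pf Let $S'\to S$ be a surjection of artinian local $k$-algebras with residue field $k$, whose kernel has square zero. Let $\mathcal E\in\cS(S)$ and let $H'$ be the evaluation of its crystal at $S'$. By the Grothendieck--Messing theorem [Me], the lifts of $\mathcal E$ correspond to the lifts of $\omega$ to direct summands $\omega'$ of $H'$ (Lagrangian ones in the polarized case). The maps $F$ and $V$, and thus the submodules $N_i'\subset H'$, do not depend on the lift. The Frobenius endomorphism of $S'$ factors through $S$. So (1), applied to any lift, shows that all $N'_i$ are direct summands.

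As the modules $N_1/(N_i+I_1)$ are free, $N_1$ has a basis such that $I_1$ and each $N_i$ are spanned by subsets of it. We lift it to a basis of $N_1'$ adapted to the $N_i'$. This gives a lift $I'\subset N_1'$ of $I_1$ with all $N_1'/(N_i'+I')$ free. Let $\omega'$ be a lift of $\omega$ that contains $I'$. In the polarized case $I'$ is isotropic, so we can take $\omega'$ to be Lagrangian. The map $\omega'/I'\to H'/N_1'$ is a split injection, as it is so over $S$. Thus $H'/(N_i'+\omega')$ is an extension of the free module $H'/(N_1'+\omega')$ by $N_1'/(N_i'+I')$. Hence $\omega'$ defines a point of $\cS(S')$. This proves that $\cS$ is formally smooth.

Now let $S=k$ and $S'=k[\varepsilon]/(\varepsilon^2)$. Let $\xi$ be an endomorphism of $H$ that preserves all $N_i$ and that, in the polarized case, lies in the symplectic Lie algebra. Then $(1+\varepsilon\xi)\omega$ is a tangent vector to $\cS$. The map $\theta_j$ is constant along it, as $(1+\varepsilon\xi)^{(p)}=1$. So the derivative of $A_j$ along it is $\theta_j\circ\xi|_{U_j}$. The restriction of $\xi$ to $N_1$ can be any endomorphism that preserves the $N_i$. Thus $\xi$ can induce any tuple of endomorphisms of the spaces $N_{h_j-1}/N_{h_j}$. As each $\theta_j$ is surjective, the derivative of $(A_0,\ldots,A_l)$ is surjective.\eop

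\subsection{Splitting over perfect rings}\label{S32}

Over a perfect ring $P$, the category of $p$-divisible groups is antiequivalent to the category of Dieudonn\'e modules, i.e. of finite projective $W(P)$-modules with operators $\phi$ and $\vartheta$. This is a theorem of Gabber, cf. [La, Thm. D]. The next lemma is an analogue of the Hodge--Newton decomposition of [Ka], with the roles of $\phi$ and $p$ exchanged.

\begin{lemma}\label{L2}
Let $P$ be a perfect local $k$-algebra with residue field $k$, and let $\mathcal O(\cS)\to P$ be a local $k$-homomorphism. The resulting Dieudonn\'e module $\cM$ over $P$ has a direct sum decomposition
$$\cM=\cM_*\oplus\cM_0\oplus\cdots\oplus\cM_l$$
into Dieudonn\'e modules, with $\cM_*=0$ in the unpolarized case, such that $\cM_j$ has rank $n_j(2h_j+1)$ and we have
$$\phi^2\cM_*\subset p\cM_*\quad\text{and}\quad\phi^{h_j+1}\cM_j\subset p\cM_j\subset\phi^{h_j}\cM_j.\leqno(2)$$
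\end{lemma}

\pf As $\phi$ is nilpotent modulo $p$, $\cM$ is a module over the twisted power series ring $\Lambda:=W(P)[[\phi]]$. This ring is local and we have $\phi\Lambda=\Lambda\phi$.

At the closed point we choose generators of the Jordan blocks of $\phi$ modulo $p$, in each of the given summands separately. The kernels of the powers of $\phi$ on $\cM/p\cM$ commute with base change. So we can lift a generator of a block of size $s_a$ to an element $e_a\in\cM$ such that $\phi^{s_a}e_a=pf_a$ for some $f_a\in\cM$. The $e_a$ generate $\cM$ over $\Lambda$. So do the $f_a$, since the elements $\vartheta f_a=\phi^{s_a-1}e_a$ give a basis of $\omega$. For the column vector $e=(e_a)$ we get
$$pe=C\Delta e,\qquad \Delta:=\diag(\phi^{s_a}).$$
Here $C$ is an invertible matrix over $\Lambda$. Modulo the maximal ideal of $\Lambda$, it is block diagonal with respect to the groups of sizes $\{1,2\},\{h_0,h_0+1\},\ldots,\{h_l,h_l+1\}$.

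We cut between two consecutive groups. Accordingly we write $e=(e_1,e_2)$, $C=(C_{\alpha\beta})$, and $\Delta=\diag(\Delta_1,\Delta_2)$, with all exponents in $\Delta_1$ less than all exponents in $\Delta_2$. The operations $Q\mapsto\Delta_1^{-1}Q\Delta_2$ and $Q\mapsto\Delta_2Q\Delta_1^{-1}$ strictly raise the $\phi$-adic order of matrices. Hence successive approximation gives matrices $X$ and $Y$ over $\Lambda$ such that
\begin{align*}
Y&=\Delta_1^{-1}(C_{11}+YC_{21})^{-1}(C_{12}+YC_{22})\Delta_2,\\
X&=\bigl((C_{22}+XC_{12})\Delta_2X\Delta_1^{-1}-C_{21}\bigr)C_{11}^{-1}.
\end{align*}
Their entries lie in the maximal ideal. Thus $e_1':=e_1+Ye_2$ and $e_2':=Xe_1+e_2$ together generate $\cM$, and we have
$$pe_1'=(C_{11}+YC_{21})\Delta_1e_1'\quad\text{and}\quad pe_2'=(C_{22}+XC_{12})\Delta_2e_2'.$$
By repeating this step, we can assume that $C$ is block diagonal.

Let $\cM_*,\cM_0,\ldots,\cM_l$ be the $\Lambda$-submodules generated by the groups of generators. The relation $pe=C\Delta e$ gives (2) and the stability under $\vartheta$. It also shows that each submodule is spanned over $W(P)$ by the corresponding elements $\phi^ie_a$ with $i<s_a$. The total number of these elements is the rank of $\cM$. So they form a basis, and the sum is direct.\eop

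At each geometric point of $\Spec P$, the slopes of $\cM_j$ lie in $[1/(h_j+1),1/h_j]$ and those of $\cM_*$ lie in $[1/2,1]$. These intervals are disjoint. So the projectors of the decomposition are {\it slope projectors}, and they commute with base changes and quasi-isogenies. Let $\cM^\flat:=\oplus_{j=0}^l\cM_j$. In the polarized case $\cM^\flat$ has half the rank and its slopes are at most $1/3$. Hence $\cM^\flat$ and $\cM_*$ are isotropic and dual to each other.

Let $h:=h_j$. From (2) we get that $I_{h-1}=\oplus_{i\ge j}\vartheta\cM_i/p\cM_i$ and that
$$P\otimes U_j=\vartheta\cM_j/\phi^h\cM_j.\leqno(3)$$
The operator $\Psi:=p\phi^{-h}$ preserves $\cM_j$. For $v\in\cM_j$ we have $\vartheta v=\phi^{h-1}(\Psi v)$ and $\vartheta(\Psi v)=\Psi(\vartheta v)$. Thus {\it $A_j$ is the linearization of the operator induced by $\Psi$ on} (3).

For $M'$ too we define $U_j$ and $A_j$ by (3) and $\Psi$. The classes of the elements $\vartheta e$ of the $n_j$ copies of $M(h_j)$ form the {\it standard basis} of this $U_j$. In this basis we have $A_j=1$.

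\begin{lemma}\label{L3}
Let $K\supset k$ be an algebraically closed field. Let $Q$ be a Dieudonn\'e module over $K$ of rank $n(2h+1)$ such that $\phi^{h+1}Q\subset pQ\subset\phi^hQ$. We assume that $U:=\vartheta Q/\phi^hQ$ has a basis of $n$ elements fixed by $\Psi=p\phi^{-h}$. Then there exists an isomorphism $W(K)\otimes(M(h)\oplus M(h+1))^n\to Q$ that takes the standard basis to this basis.
\end{lemma}

\pf We write $Q=Q_1\oplus Q_2$, with $\Psi$ bijective on $Q_1$ and topologically nilpotent on $Q_2$. Both summands are Dieudonn\'e modules, and $\phi^hQ_1=pQ_1$. As $\Psi$ is bijective on $U$, we have $\vartheta Q_2=\phi^hQ_2$, i.e. $\phi^{h+1}Q_2=pQ_2$. Thus $\vartheta$ identifies $Q_1/\phi Q_1$ with $U$.

By Lang's theorem, the given basis lifts to elements of $Q_1$ fixed by $\Psi$. They define a surjection $W(K)\otimes M(h)^n\to Q_1$. It is bijective, as $Q_1/pQ_1=Q_1/\phi^hQ_1$ has dimension $nh$. In the same way $Q_2$ is a direct sum of copies of $W(K)\otimes M(h+1)$, and its rank shows that there are $n$ of them.\eop

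\section{Closures of leaves as closures of orbits}\label{S4}

\subsection{Gluing}\label{S41}

Let $\cM$ be as in Lemma \ref{L2}, or a base change of such a module to a perfect ring, or the Dieudonn\'e module of $\tilde E'$. In each case the modules $U_j$ have chosen bases. For a point $\pi$ of $\Rep$ with values in the base ring, let
$$\cM(\pi):=\Bigl\{(v_j)\in\bigoplus_{j=0}^l\vartheta\cM_j\Bigm| \bar v_j=\pi_j(\bar v_0)\text{ for }1\le j\le l\Bigr\},$$
where $\bar v_j$ is the class of $v_j$ in (3). This is a free module over the ring of Witt vectors. It is a Dieudonn\'e module, because by (2) both $\phi$ and $\vartheta$ map $\vartheta\cM_j$ into $\phi^{h_j}\cM_j$. In the unpolarized case let $\tilde\cM(\pi):=\cM(\pi)$. In the polarized case let $\tilde\cM(\pi)$ be the direct sum of $\cM(\pi)$ and of its dual lattice in $\cM_*[1/p]$. We have $p\cM\subset\tilde\cM(\pi)\subset p^{-1}\cM$.

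As the $\pi_j$ are surjective, the gluing can be undone:

\medskip
{\bf (R)} The image of $\tilde\cM(\pi)$ under the $j$-th slope projector is $\vartheta\cM_j$, and $\cM(\pi)/\oplus_j\phi^{h_j}\cM_j$ is the graph of $\pi$. Thus $\tilde\cM(\pi)$ determines the lattice $\cM$ and the maps $\pi_j:U_0\to U_j$.

\medskip
For $\pi\in\Rep(k)$, let $D_\pi$ and $D'_\pi$ be the $p$-divisible groups over $k$ whose Dieudonn\'e modules are $M(\pi)\subset M$ and $M'(\pi)\subset M'$.

\begin{lemma}\label{L4}
The $p$-divisible groups $D'_\pi$ and $D'_\pi\times(D'_\pi)^{\rm t}$ have $i$-number at most $2$.
\end{lemma}

\pf Let $Q$ be the Dieudonn\'e module of either group. For $u\in\End(Q)[1/p]$, let $u_+$, $u_0$, and $u_-$ be its components of positive, zero, and negative slopes for the conjugation by $\phi$. By [Va, Subsect. 1.2 and Cor. 1.4.2], the $i$-number is at most the level torsion. So it suffices to show that for $u\in p^2\End(Q)$ and $i\ge0$, the elements $\phi^iu_+\phi^{-i}$, $\phi^iu_0\phi^{-i}$, and $\phi^{-i}u_-\phi^i$ preserve $Q$.

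The lattice $M'(\pi)$ lies between $\phi Q_1$ and $Q_1:=\vartheta M'$, and $Q_1$ is a direct sum of modules $M(h)$ with $h\ge3$. The dual lattice lies between $\vartheta Q_2$ and $Q_2$, where $Q_2$ is a direct sum of modules with bases $e,\ldots,\vartheta^{h-1}e$ such that $\vartheta^he=pe$ and $h\ge3$. We give the weight $i/h$ to the basis element $\phi^ie$ of $Q_1$ (resp. $\vartheta^ie$ of $Q_2$), and the weight $1$ to $p$. This defines a decreasing filtration $(Q^{\ge t})_{t\in\mathbb R}$ of $Q[1/p]$ with
$$Q^{\ge1/3}\subset Q\subset Q^{\ge0}.$$
It is compatible with the slope decomposition, and $\phi$ shifts it by exactly $\lambda$ on the part of slope $\lambda$.

An element of $\End(Q)$ maps $Q^{\ge t}$ into $Q^{\ge t-4/3}$; it suffices to check this for $1/3\le t<4/3$, where it is clear. Thus $u\in p^2\End(Q)$ raises weights by at least $2/3$. The same then holds for the three elements listed above. Therefore they preserve $Q$.\eop

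\subsection{The local structure theorem}

Let $\cY$ be the variety of pairs $(\pi,A)$, where $\pi\in\Rep$ and where $A=(A_j)_{0\le j\le l}$ is a tuple of $n_j\times n_j$ matrices. The group $L$ acts on $\cY$ by the rule
$$\gamma\cdot(\pi,A):=\bigl((\gamma_j\pi_j\gamma_0^{-1})_j,\ (\gamma_j^{(q_j)}A_j\gamma_j^{-1})_j\bigr),$$
where $\gamma_j^{(q_j)}$ is obtained by raising all entries to the power $q_j$. This action describes the changes of bases of the modules $U_j$. By Lang's theorem, each orbit on which all $A_j$ are invertible contains a point of the form $(\pi',1)$.

\begin{thm}\label{T4}
Let $\pi,\pi'\in\Rep(k)$ and let $y:=(\pi,0)$. Let $Y$ be the reduced closure in $\cY$ of the orbit of $(\pi',1)$. In both the unpolarized and the polarized case, $Z(\tilde D'_{\pi'},\tilde D_\pi)$ is non-empty if and only if $y\in Y$. If so, then for some $a\ge0$ it has the same perfection as $\Spec\hO_{Y,y}[[t_1,\ldots,t_a]]$.
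\end{thm}

\pf We use the following fact several times. A quasi-isogeny of $p$-divisible groups which becomes an isomorphism over a larger ring is an isomorphism, cf. [RZ, Prop. 2.9]. By an {\it arc} of a complete local $k$-algebra, or of its spectrum, we mean a local $k$-homomorphism from it to $k[[\tau]]$. Let $\cR$ be the integral closure of $k[[\tau]]$ in $k_1$. It is a perfect valuation ring with residue field $k$, and we have $W(\cR)=W(\cR)[1/p]\cap W(k_1)$.

Let $R_1:=\mathcal O(\cS)\widehat\otimes_k\hO_{\Rep,\pi}$. By Lemma \ref{L1}, we have
$$R_1=\hO_{\cY,y}[[t_1,\ldots,t_a]].$$
Over the perfection of $R_1$ we perform the gluing with the universal point of $\Rep$. We get a $p$-divisible group which is the quotient of the universal deformation $\mathcal E$ of $\tilde E$ by a finite locally free subgroup scheme of $\mathcal E[p^2]$. This subgroup scheme is defined over $\Omega:=\Spec R_1^{1/p^n}$ for some $n$. So the quotient is defined over $\Omega$, and so is its principal quasi-polarization in the polarized case. It is a deformation of $\tilde D_\pi$, and thus it defines a morphism
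$$f:\Omega\to\Spec R_{\tilde D_\pi}.$$
Let $\mathcal C:=\mathcal C(\tilde D'_{\pi'},\tilde D_\pi)$.

\medskip
{\bf Step 1: $f^{-1}(\mathcal C)$ is the inverse image in $\Omega$ of the orbit of $(\pi',1)$.} We consider a geometric point of $\Omega$, with Dieudonn\'e module $\cM$ and with image $(\pi'',A)$ in $\cY$. By (R), an isomorphism between $\tilde\cM(\pi'')$ and the Dieudonn\'e module of $\tilde D'_{\pi'}$ identifies the summands of $\cM^\flat$ with those of $M'$. The induced isomorphisms of the spaces $U_j$ take $(\pi'',A)$ to $(\pi',1)$.

Conversely, if $(\pi'',A)$ is in the orbit, then we can change bases so that it equals $(\pi',1)$. Lemma \ref{L3} then gives an isomorphism between $\cM^\flat$ and the scalar extension of $M'$ that respects the glued lattices. In the polarized case we extend it by duality.

\medskip
{\bf Step 2: $f$ is finite and radicial.} By Lemma \ref{L7} of Appendix A, it suffices to show that two arcs of $\Omega$ with the same image are equal. The two arcs give two deformations of $\tilde E$ over $k[[\tau]]$, whose glued groups are isomorphic deformations of $\tilde D_\pi$. We get a quasi-isogeny between the two deformations of $\tilde E$ that lifts the identity. By (R) it is an isomorphism over $\cR$, and thus also over $k[[\tau]]$. So the two arcs agree on $\mathcal O(\cS)$, and by rigidity the quasi-isogeny is the identity. Again by (R), they agree on $\hO_{\Rep,\pi}$. Thus they agree on $R_1$, and hence on $R_1^{1/p^n}$.

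\medskip
{\bf Step 3: $\mathcal C$ is contained in $f(\Omega)$.} The set $f(\Omega)$ is closed, and the generic points of arcs are dense in $\mathcal C$. So let $\mathcal D$ be a deformation of $\tilde D_\pi$ over $k[[\tau]]$, equipped with an isomorphism $\mathcal D_{k_1}\cong\tilde D'_{\pi',k_1}$. It suffices to show that it comes from an arc of $\Omega$ after we replace $k[[\tau]]$ by its normalization in a finite extension of $k((\tau))$. We make such replacements without mention.

Let $\cN$ be the Dieudonn\'e module of $\mathcal D_{\cR}$. The break points that separate the slope intervals of Subsection \ref{S32} are common to the Newton polygons of $\tilde E$ and $\tilde E'$. By Lemma \ref{L6} of Appendix A, the slope projectors of the generic fibre preserve $\cN[1/p]$ and specialize to the slope projectors of $\tilde D_\pi$.

The gluing gives a quasi-isogeny $\mathcal D_{k_1}\to\tilde E'_{k_1}$, whose product with $p$ is an isogeny. By taking the schematic closure of the kernel of this isogeny, we extend it to a quasi-isogeny $\mathcal D\to\mathcal E_1$ over $k[[\tau]]$. The Dieudonn\'e module $\cM$ of $\mathcal E_{1,\cR}$ is the intersection of $\cN[1/p]$ with the Dieudonn\'e module of $\tilde E'_{k_1}$. Therefore it is stable under the slope projectors, and we write $\cM=\cM_*\oplus\cM^\flat$ with $\cM^\flat=\oplus_j\cM_j$. In the polarized case, $\cM$ is self-dual, and $\cN$ is the direct sum of $\cN^\flat:=\cN\cap\cM^\flat[1/p]$ and of its dual, because this is so over $k_1$. In the unpolarized case let $\cN^\flat:=\cN$. For the same reason we have
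$$\bigoplus_j\phi^{h_j}\cM_j\subset\cN^\flat\subset\vartheta\cM^\flat.$$

The second inclusion corresponds to an isogeny. So its colength is the same in both fibres, namely $n_1+\cdots+n_l$. The special fibre of $\vartheta\cM^\flat$ contains $M(\pi)$ and is stable under the slope projectors. By (R) it contains $\vartheta M$. But $M(\pi)$ has the same colength $n_1+\cdots+n_l$ in $\vartheta M$. We conclude that the special fibre of $\cM^\flat$ is $M$. Thus $\mathcal E_1$ is a deformation of $\tilde E$.

The two fibres of $\mathcal E_1$ have the same Jordan type. By (1), each module $H/(N_i+\omega)$ has the same dimension in the two fibres, so it is free. Hence $\mathcal E_1$ comes from an arc of $\cS$. The image of $\cN^\flat$ in $\oplus_j\cR\otimes U_j$ is torsion free of rank $n_0$. It surjects onto $\cR\otimes U_0$, by Nakayama's lemma. So it is the graph of a point of $\Rep(\cR)$ that lifts $\pi$. We have obtained an arc of $R_1$, and thus one of $\Omega$. Its glued group is related to $\mathcal D$ by a quasi-isogeny which lifts the identity and which is an isomorphism over $\cR$. Therefore it is isomorphic to $\mathcal D$ as a deformation.

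\medskip
{\bf Step 4: conclusion.} By Step 2, $f$ is a homeomorphism onto a closed subset, and by Step 3 this subset contains $\mathcal C$. The morphism $\Omega\to\cY$ is flat. So by Step 1, the closure of $f^{-1}(\mathcal C)$ is the inverse image $\Omega_Y$ of $Y$, which we endow with the reduced structure. It is non-empty if and only if $y\in Y$, and then it has the same perfection as $\Spec\hO_{Y,y}[[t_1,\ldots,t_a]]$. The morphism $\Omega_Y\to Z(\tilde D'_{\pi'},\tilde D_\pi)$ is finite, radicial, and surjective. Thus it induces an isomorphism of perfections, cf. [BS, Lemma 3.8].\eop

\subsection{Proof of Theorem \ref{T2}}\label{S43}

For each tuple $A'$ of matrices we have
$$(\pi,0)\in\overline{L(\pi',A')}\iff\pi\in\overline{L\pi'}.\leqno(4)$$
The direct implication follows by projecting to $\Rep$. For the converse, we note that a scalar $t\in\mathbb G_m\subset L$ fixes $\pi'$ and multiplies $A'_j$ by $t^{q_j-1}$. So the closure of $L(\pi',A')$ contains $(\pi',0)$, and hence it contains $\overline{L\pi'}\times\{0\}$. Theorem \ref{T2} follows from (4), Theorem \ref{T4}, and Lemma \ref{L4}.\eop

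\section{Arbitrary singularities}\label{S5}

\subsection{Deformations to normal cones}\label{S51}

Let $f=(f_1,\ldots,f_s)$ be a tuple of polynomials in $k[u]=k[u_1,\ldots,u_n]$. Let $T^+(f)$ be the affine scheme with coordinates $u,\epsilon,z_1,\ldots,z_s$ and with equations $\epsilon z_i=f_i(u)$. It has the closed subvariety
$$T(f):=\Spec k[u,\epsilon,f_1/\epsilon,\ldots,f_s/\epsilon],$$
which is the closure of the locus $\epsilon\ne0$.

The variety $T(f)$ depends only on the ideal generated by $f$. If we add a variable $u'$ and a generator $u'-g(u)$, then $T(f)$ is replaced by $T(f)\times\mathbb A^1$. By introducing variables for products, we can thus make $f$ {\it standard}. This means that $f_i=\det(B_i(u))$, where $B_i(u)$ is a $2\times2$ matrix of polynomials of degree at most $1$ whose upper left entry is $1$.

\begin{lemma}\label{L5}
Let $\cX$ be a reduced equidimensional $k$-scheme of finite type and let $x\in\cX(k)$. There exist a standard tuple $f$ and a $k$-valued point $\xi$ of $T(f)$ with $u=0$ and $\epsilon=0$, such that $\hO_{T(f),\xi}$ is a ring of formal power series over $\hO_{\cX,x}$.
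\end{lemma}

\pf After multiplying by $\mathbb A^1$ and shrinking, we can assume that $\cX$ has positive dimension and is closed in $\mathbb A^n$, of codimension $e\ge1$. We choose a smooth point on each irreducible component. We take general linear coordinates, and a column $g$ of $e$ general linear combinations of generators of the ideal of $\cX$. Then the Jacobian matrix $J$ of $g$ with respect to $u_1,\ldots,u_e$ is invertible at the chosen points. So there exists a multiple $h\in k[u]$ of $\det(J)$ such that $h(x)=0$ and $\cX$ is the closure of $\{g=0,\ h\ne0\}$.

We embed $\mathbb A^e$ in $\mathbb A^n$ via the first $e$ coordinates. Let $\cX^+$ be the reduced closure of
$$\{(u,v)\in\mathbb A^n\times\mathbb A^e\mid h(u)\ne0,\ g(u-h(u)v)=0\}.$$
The map $(u,v)\mapsto(u-h(u)v,v)$ fixes $(x,0)$ and is \'etale there. Near this point, $h(u-h(u)v)$ is a unit times $h(u)$. So near $(x,0)$, the scheme $\cX^+$ is the inverse image of $\cX\times\mathbb A^e$.

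On the other hand, Taylor's formula gives
$$g(u-hv)=g(u)-hJ\cdot(v-hJ^{-1}Q(u,v)),$$
where $Q$ has order at least $2$ in $v$. The polynomial map $(u,v)\mapsto(u,v-hJ^{-1}Q)$ fixes $(x,0)$ and is \'etale there. Near this point, $\cX^+$ is the inverse image under it of the closure $\Gamma$ of the graph of the rational map $h^{-1}J^{-1}g:\mathbb A^n\dashrightarrow\mathbb A^e$. Therefore $\hO_{\Gamma,(x,0)}\cong\hO_{\cX,x}[[v_1,\ldots,v_e]]$.

Let $f_1,\ldots,f_e$ be the entries of $\det(J)J^{-1}g$ and let $f_{e+1}:=h\det(J)$. The open subset $z_{e+1}\ne0$ of $T(f)$ is $\Gamma\times\mathbb G_m$. We take $\xi:=((x,0),1)$; it has $\epsilon=0$, as $h(x)=0$. It remains to make $f$ standard and to translate $u$.\eop

\subsection{Configurations of subspaces}

\begin{prop}\label{P1}
Let $f$ be a non-empty standard tuple. Let $\xi$ be a $k$-valued point of $T^+(f)$ with $u=0$ and $\epsilon=0$. There exist integers $n_0,\ldots,n_l$ and points $y=(\pi,0)$ and $y'=(\pi',A')$ of $\cY$, with all $A'_j$ invertible, such that the reduced closure $Y$ of $Ly'$ has the following two properties:

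\medskip
{\bf (i)} we have $y\in Y$ if and only if $\xi\in T(f)$;

\smallskip
{\bf (ii)} if $y\in Y$, then $\hO_{Y,y}$ is a ring of formal power series over $\hO_{T(f),\xi}$.
\end{prop}

\pf {\bf Step 1: determinants.} Let $a:=1+2s$ and $b:=n+2s$. Let $X$ be a $b\times a$ matrix of variables. Its rows are the rows $1,\ldots,n$ and two further rows for each $i\le s$. Its columns are the column $1$ and two further columns for each $i$. Let $X^{[i]}$ be the $2\times2$ submatrix that belongs to $i$. We identify $u_\nu$ with $X_{\nu1}$. Let $\delta$ be the tuple formed by the following polynomials:

\smallskip
$\bullet$ the differences $X_{\nu c}-X_{\nu1}$, for $\nu\le n$ and $c\ne1$;

$\bullet$ each entry of $X^{[i]}$ minus the corresponding entry of $B_i(X_{1c},\ldots,X_{nc})-B_i(0)$, where $c$ is the column of that entry;

$\bullet$ the determinants $\det(B_i(0)+X^{[i]})$.

\smallskip
The linear forms in this list, together with $u$, are part of a system of coordinates. Modulo these forms, the $i$-th determinant is $f_i(u)$. So there is an isomorphism $T^+(\delta)\cong T^+(f)\times\mathbb A^{ab-n}$ that takes $T(\delta)$ onto $T(f)\times\mathbb A^{ab-n}$. We denote the point $(\xi,0)$ again by $\xi$. It has $X=0$ and $\epsilon=0$. Its $z$-coordinates are $0$ for the linear forms and are the given ones for the determinants.

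Each member $\delta_j$ of $\delta$ has the form $\det(C+\Xi XH)$. Here $C$ is a square matrix of size $e\in\{1,2\}$ and of rank $e-1$, while $\Xi:k^b\to k^e$ is surjective and $H:k^e\to k^a$ is injective. We choose a complement $K$ of $\Image(H)$. We define a surjective map $(C_j,\Xi_j):k^a\oplus k^b\to k^a$ by the rule
$$(H\eta+\kappa,\,w)\mapsto H(C\eta+\Xi w)+\kappa\qquad(\eta\in k^e,\ \kappa\in K).$$
Then $C_j$ has rank $a-1$ and we have $\delta_j=\det(C_j+\Xi_jX)$.

\medskip
{\bf Step 2: the point $y'$.} Let $n_0:=a+b$, and let $(v,w)$ be the coordinates of $k^{n_0}=k^a\oplus k^b$. The tuple $\pi'$ consists of surjections of three types:

\smallskip
{\bf (I)} the linear forms $v_1,\ldots,v_a$, and $v_1+\cdots+v_a$, and the quotient maps by the $b+1$ lines spanned by the basis vectors of $k^b$ and by their sum;

{\bf (II)} the linear forms $v_1+w_\beta$ and $v_2+w_\beta$, for $1\le\beta\le b$;

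{\bf (III)} the maps $(C_j,\Xi_j)$ of Step 1.

\smallskip
Let $A'_j:=1$ for $j\ge1$. Let $A_0'$ be an invertible matrix whose lower left $b\times a$ block is non-zero.

The scheme-theoretic stabilizer in $\GL_{n_0}$ of the kernels of type (I) is the smooth connected group $G$ formed by the non-zero scalar multiples of the matrices
$$g_0=g_0(X,\epsilon):=\begin{pmatrix}1_a&0\\X&\epsilon1_b\end{pmatrix},\qquad\epsilon\ne0.$$
The group $\prod_{j\ge1}\GL_{n_j}$ acts freely on $\cY$. It makes $\cY$ a torsor over a variety $\bar\cY$, which is a vector bundle over the product of the Grassmannians of the kernels $\Ker(\pi_j)$. We denote images in $\bar\cY$ by bars. Let $Y_1$ be the reduced closure of $G\bar y'$. The locus in $\bar Y$ where the tuple of kernels of type (I) is a $\GL_{n_0}$-translate of that of $y'$ is open, and it is the bundle $\GL_{n_0}\times^GY_1$ over $\GL_{n_0}/G$.

The point $y$ constructed below has the same kernels of type (I) as $y'$. So we have $y\in Y$ if and only if $\bar y\in Y_1$, and in this case $\hO_{Y,y}$ is a ring of formal power series over $\hO_{Y_1,\bar y}$.

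\medskip
{\bf Step 3: a chart.} Let $\mathbb O$ be the variety with coordinates $(X,\epsilon,z,\rho)$. Here $X$ runs through a small open neighborhood of $0$, and $\epsilon$, $z=(z_j)$, and one further variable $\rho$ are unrestricted. For each $j\ge1$ we define a square matrix $g_j$ and a surjective map $\tilde\pi_j$ over $\mathbb O$ with two properties. First, the matrices $g_j$ and $\epsilon g_j^{-1}$ are regular on $\mathbb O$, as is also the case for $g_0$. Second, on the locus defined by the equations $\epsilon z_j=\delta_j(X)$ we have
$$\pi'_jg_0=g_j\tilde\pi_j.\leqno(5)$$

For type (I), let $\tilde\pi_j:=\pi'_j$ and let $g_j$ be induced by $g_0$. For type (II), let $g_j:=1$ and $\tilde\pi_j:=\pi_j'g_0$. Thus $\tilde\pi_j$ is the form $v_\alpha+(Xv)_\beta+\epsilon w_\beta$, with $\alpha\in\{1,2\}$.

For type (III), we have $\pi_j'g_0=(C_j+\Xi_jX,\ \epsilon\Xi_j)$. Gaussian elimination gives matrices $P_j(X)$ and $P'_j(X)$, regular and invertible near $X=0$, such that
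$$P_j(C_j+\Xi_jX)P_j'=\diag(1,\ldots,1,\delta_j).$$
Let $\zeta_j$ be the last row of $P_j\Xi_j$, and let $\Xi_j'$ be formed by the other rows. As $\pi_j'$ is surjective, $\zeta_j$ is non-zero near $X=0$. Let
$$g_j:=P_j^{-1}\diag(1,\ldots,1,\epsilon),\qquad
\tilde\pi_j:=\begin{pmatrix}1_{a-1}&0&\epsilon\Xi_j'\\0&z_j&\zeta_j\end{pmatrix}\diag(P_j',1_b)^{-1}.$$

For $0\le j\le l$ let
$$\tilde A_j:=(\epsilon g_j^{-1})^{(q_j)}A_j'g_j\quad\text{and}\quad m_j:=\frac{q_j-1}{q_0-1}-1.$$
Each $m_j$ is a non-negative integer, as $q_j$ is a power of $q_0$. We define
$$\psi:\mathbb O\to\cY,\qquad\psi(X,\epsilon,z,\rho):=\bigl((\tilde\pi_j)_j,\ (\rho(\rho\epsilon)^{m_j}\tilde A_j)_j\bigr),$$
and we take $y:=\psi(\xi,0)$. It has the form $(\pi,0)$.

The composite $\bar\psi:\mathbb O\to\bar\cY$ is an immersion, because we can recover the coordinates by functions that are regular near its image. Indeed, for each $\beta$ the two forms $\tilde\pi_j$ of type (II) have independent restrictions to the $(v_1,v_2)$-plane, and their difference is $v_1-v_2$. So their kernels determine them, and this gives $X$ and $\epsilon$. Next, the quotient of $z_j$ by a non-zero entry of $\zeta_j$ is, up to sign, a ratio of two maximal minors of $\tilde\pi_j\diag(P_j',1_b)$. This gives $z$. Finally, at $X=0$ the lower left block of $\tilde A_0$ is congruent modulo $\epsilon$ to that of $A_0'$. We shrink $\mathbb O$ to the locus where a suitable entry of $\tilde A_0$ is invertible. This is a condition on $(X,\epsilon)$ alone, and it holds at $(0,0)$. As $m_0=0$, the component $A_0=\rho\tilde A_0$ then gives $\rho$.

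\medskip
{\bf Step 4: comparison.} Let $T:=(T(\delta)\times\mathbb A^1)\cap\mathbb O$; it is an integral closed subscheme of $\mathbb O$. We consider a point of $T$ with $\epsilon\rho\ne0$. We choose $t$ with $t^{q_0-1}=\rho\epsilon$, and we define $\gamma\in L$ by $\gamma_j:=t\epsilon g_j^{-1}$. From (5) we get
$$\gamma_j\pi_j'\gamma_0^{-1}=\tilde\pi_j,\qquad
\gamma_j^{(q_j)}A_j'\gamma_j^{-1}=t^{q_j-1}\epsilon^{-1}\tilde A_j=\rho(\rho\epsilon)^{m_j}\tilde A_j.$$
So $\psi$ maps this point to $\gamma y'$. The elements $\gamma_0$ obtained in this way form a dense open subset of $G$. Therefore $\bar\psi(T)$ is dense in $Y_1$. As $\bar\psi$ is an immersion, $\bar\psi(T)$ is an open subscheme of $Y_1$, and as a set it equals $Y_1\cap\bar\psi(\mathbb O)$. Thus we have $\bar y\in Y_1$ if and only if $\xi\in T(\delta)$, and in this case $\hO_{Y_1,\bar y}\cong\hO_{T(\delta),\xi}[[\rho]]$. Together with Steps 1 and 2, this proves (i) and (ii).\eop

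\subsection{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}

We can assume that $\cX$ is reduced. Lemma \ref{L5} and Proposition \ref{P1} give an orbit closure $Y$ and a point $y=(\pi,0)\in Y$ such that $\hO_{Y,y}$ is a ring of formal power series over $\hO_{\cX,x}$. The dense orbit of $Y$ contains a point of the form $(\pi'',1)$. Let $D:=D_\pi$ and $D':=D'_{\pi''}$. Part (a) follows from Lemma \ref{L4} and the unpolarized case of Theorem \ref{T4}.

We now take the polarized case. Let $g$ be the height of $D$. Let $C\subset\mathcal A_g$ be the central leaf of $\tilde D'$, and let $z\in\mathcal A_g(k)$ be a point whose principally quasi-polarized $p$-divisible group is $\tilde D$. The morphism $\Spec R_{\tilde D}\to\mathcal A_g$ is flat, so the inverse image of $\bar C$ is the closure of $\mathcal C(\tilde D',\tilde D)$. Thus Theorem \ref{T4} shows that $z\in\bar C$ and that $\hO_{\bar C,z}$ has the required perfection.

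As $D'$ and $(D')^{\rm t}$ have no common slope, all principal quasi-polarizations of $D'\times(D')^{\rm t}$ over an algebraically closed field are isomorphic. From this and Lemma \ref{L4} we get that $C$ is a level $m$ stratum for all $m\ge2$. Thus (b) holds.

If $k=\bar{\mathbb F}_p$ and $p>2$, then the prime-to-$p$ Hecke orbit of each point of $C(k)$ is dense in $C$. This is the Hecke orbit conjecture of Chai and Oort, cf. [DH, Thm. I]. Corollary \ref{C1} follows.\eop

\subsection{Proof of Corollary \ref{C2} (b)}

The following problem is NP-complete, cf. [Sc]. Given a list of triples $(\alpha,\beta,\gamma)$ of indices in $\{1,\ldots,n\}$, decide whether there exists $v\in\{0,1\}^n$ such that for each triple exactly one of $v_\alpha,v_\beta,v_\gamma$ equals $1$. We pass to approximate solutions, as in [GSS]. Let $f$ be the standard tuple in the variables $u_0,\ldots,u_n$ formed by $f_1:=u_0^2$, by all $u_\nu(u_\nu-u_0)$ with $\nu\ge1$, and by $u_\alpha+u_\beta+u_\gamma-u_0$ and $u_\alpha u_\beta$ for all triples. Let $\xi$ be the point of $T^+(f)$ with $u=0$, $\epsilon=0$, and $z=(1,0,\ldots,0)$.

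If $v$ is a solution, then the curve $u=(\tau,\tau v)$, $\epsilon=\tau^2$ shows that $\xi\in T(f)$. Conversely, if $\xi\in T(f)$, then $T(f)$ has an arc through $\xi$ with $\epsilon\ne0$. Along it we have $f_i/u_0^2\in\tau k[[\tau]]$ for $i>1$. So the ratios $u_\nu/u_0$ are integral, their residues lie in $\{0,1\}$, and these residues form a solution.

Let $\pi$ and $\pi'$ be as in Proposition \ref{P1}. They can be chosen over $\mathbb F_p$ and computed in polynomial time, as $\pi$ involves only the values of $P_j$ and $P_j'$ at $X=0$. The same then holds for the Dieudonn\'e modules $M(\pi)$ and $M'(\pi')$ modulo $p^m$. By Proposition \ref{P1} (i), formula (4), and Theorem \ref{T2}, a solution exists if and only if $D'_{\pi'}$ specializes to $D_\pi$. For $m\ge2$, this holds if and only if $D'_{\pi'}[p^m]$ specializes to $D_\pi[p^m]$.\eop

\section{Appendix A: two lemmas on arcs}

Let $\cR$ be the integral closure of $k[[\tau]]$ in $k_1$, and let $\mathfrak m$ be its maximal ideal. The first lemma is a variant of the splitting results of [Ka, Sect. 2]. We give a direct proof.

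\begin{lemma}\label{L6}
Let $\cN$ be a Dieudonn\'e module over $\cR$. Let $(a,b)$ be a break point of the Newton polygons of both of its fibres. Let ${\rm pr}$ be the slope projector of $\cN_{k_1}[1/p]$ onto the part formed by the $a$ smallest slopes. Then ${\rm pr}$ preserves $\cN[1/p]$, and it specializes to the analogous projector of $\cN_k[1/p]$.
\end{lemma}

\pf Let $\cP:=\bigwedge^a\cN$, $\cP_1:=W(k_1)\otimes\cP$, and $\Theta:=p^{-b}\bigwedge^a\phi$. The submodule $\cP$ of $\cP_1$ is $p$-adically closed, and $\cP_1/\cP$ has no $p$-torsion. In both fibres, $\Theta$ has the slope $0$ with multiplicity one, and its other slopes are positive. Let $e\in\cP_1\setminus p\cP_1$ be fixed by $\Theta$. Let $\lambda$ be the linear form on $\cP_1[1/p]$ that annihilates the part of positive slopes and satisfies $\lambda(e)=1$. Let $c\ge0$ be such that $\lambda(p^c\cP_1)\subset W(k_1)$.

Let $v\in p^c\cP$ and $z:=\lambda(v)$. The sequence $\Theta^n(v)-\sigma^n(z)e$ tends to $0$ $p$-adically. In particular, for large $n$ we have $\Theta^n(v)\in\cP[1/p]\cap\cP_1=\cP$. Thus for each $m$ and all large $n$, we have $\sigma^n(z)e\in\cP+p^m\cP_1$. One coordinate of $e$ is a unit of $W(k_1)$. So the valuations of the first $m$ Witt components of $\sigma^n(z)$ are bounded from below independently of $n$. This forces $z\in W(\cR)$. Hence $\lambda$ is defined over $W(\cR)[1/p]$.

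We write $z=z_0+z_1$ with $z_0\in W(k)$ and $z_1\in W(\mathfrak m)$. The Witt components of $\sigma^n(z_1)$ tend to $0$. So for each $m$ and all large $n$ we have
$$\Theta^n(v)-\sigma^n(z_0)e\in W(\mathfrak m)\cP+p^m\cP_1.$$
If $z_0$ were $0$ for all $v$, then $\Theta$ would be topologically nilpotent on the special fibre, which is not the case. So for some $v$, the element $z_0$ has a finite valuation $i$. Then $p^ie\in\cP+p^m\cP_1$ for all $m$, and therefore $e\in\cP$.

Let $u\in\End(\cN)$ act on $\cP$ as a derivation. We have ${\rm Tr}({\rm pr}\circ u)=\lambda(u\cdot e)\in W(\cR)[1/p]$. Thus ${\rm pr}$ preserves $\cN[1/p]$. Its specialization is a projector of rank $a$ that commutes with $\phi$. The top exterior power of its image is spanned by the specialization of $e$, so the slopes of its image add up to $b$. As $(a,b)$ is a break point, there is only one such projector.\eop

\begin{lemma}\label{L7}
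Let $R\to R'$ be a local $k$-homomorphism of complete noetherian local $k$-algebras with residue field $k$. We assume that distinct arcs of $R'$ restrict to distinct arcs of $R$. Then $\Spec R'\to\Spec R$ is finite and radicial.
\end{lemma}

\pf If the closed fibre had positive dimension, then it would contain a non-constant arc, which would have the same restriction as the constant arc. So the closed fibre is artinian, and by completeness $R'$ is finite over $R$. Thus $R'\otimes_RR'$ is a complete noetherian local $k$-algebra with residue field $k$. All of its arcs factor through the diagonal. As the images of arcs are dense, the diagonal is surjective. Therefore the morphism is radicial.\eop

\end{document}
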